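\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}\newcommand{\Zb}{\mathbb Z}
\newcommand{\Tb}{\mathbb T}\newcommand{\Eb}{\mathbb E}
\newcommand{\Ac}{\mathcal A}\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}\newcommand{\Mcal}{\mathcal M}
\newcommand{\Nc}{\mathcal N}\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}\newcommand{\Vc}{\mathcal V}
\newcommand{\mf}{\mathfrak m}\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\kin}{\mathrm{kin}}\newcommand{\ini}{\mathrm{in}}
\newcommand{\rest}{\mathrm{rem}}\newcommand{\dirac}{\boldsymbol\delta}

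\begin{document}
\title{A short proof of the long time justification of wave turbulence theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of Deng and Hani that the wave kinetic equation describes the cubic nonlinear Schr\"odinger equation with Gaussian data for as long as the kinetic solution stays smooth. All their scaling laws are covered. We do not restart the expansion at intermediate times. Instead we resum the Picard series by a conformal change of the coupling constant, and estimate the new series through its Dyson equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Wave turbulence theory predicts that the spectrum of a weakly nonlinear random wave field obeys a kinetic equation. For the cubic Schr\"odinger equation, Deng and Hani \cite{DH} proved this on the whole lifespan of the kinetic solution. Their argument is long, and it relies on their short time papers \cite{DH21,DH23}. Here we prove the same theorem without using any result of those papers.

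\subsection{Setup and the main result}
Let $d\ge3$ and $L_j=\ell_jL$, with fixed aspect ratios $\ell_j>0$. The torus $\Tb=\prod_j\Rb/L_j\Zb$ has volume $V$ and dual lattice $\Lambda=\prod_jL_j^{-1}\Zb$. Write $e(x)=e^{2\pi ix}$ and $u(x)=V^{-1/2}\sum_{k\in\Lambda}\widehat u(k)e(k\cdot x)$. We study
\begin{equation}\label{nls}\tag{NLS}
(i\partial_t-\Delta)u+\alpha|u|^2u=0,\qquad \widehat u(0,k)=\sqrt{\varphi_\ini(k)}\,g_k .
\end{equation}
Here $\Delta=\frac1{2\pi}\sum_j\partial_j^2$, $\alpha=L^{-\gamma}$, and the $g_k$ are independent standard complex Gaussians. The kinetic time is $T_\kin=1/(2\alpha^2)$.

\subsubsection{The wave kinetic equation}
For $k_1-k_2+k_3=k$ put $\Omega=|k_1|^2-|k_2|^2+|k_3|^2-|k|^2$ and $\varphi_i=\varphi(\tau,k_i)$. The kinetic equation is
\begin{equation}\label{wke}\tag{WKE}
\partial_\tau\varphi=\int\big(\varphi_1\varphi_2\varphi_3-\varphi\varphi_2\varphi_3+\varphi_1\varphi\varphi_3-\varphi_1\varphi_2\varphi\big)\dirac(\Omega)\,dk_1dk_3,\qquad\varphi(0)=\varphi_\ini .
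\end{equation}

\subsubsection{The main result}
\begin{thm}\label{main}
Let $\gamma\in(0,1)$, or let $\gamma=1$ and $(\ell_j)$ lie outside a fixed Lebesgue null set. Let $\varphi_\ini\ge0$ be Schwartz, suppose \eqref{wke} has a Schwartz solution $\varphi$ on $[0,\tau_*]$, and put $T=\tau_*T_\kin$. For large $L$, \eqref{nls} has a smooth solution on $[0,T]$ with probability at least $1-e^{-(\log L)^{40d}}$, and
\[
\sup_{t\in[0,T]}\sup_{k\in\Lambda}\Big|\Eb|\widehat u(t,k)|^2-\varphi(t/T_\kin,k)\Big|\le L^{-\theta},\qquad\theta=\theta(d,\gamma)>0 .
\]
The expectation is restricted to the event that this solution exists.
\end{thm}

\begin{rem}
This is Theorem 1.1 of \cite{DH}, whose statement leaves the genericity condition at $\gamma=1$ unspecified. Our null set is given in Appendix \ref{app:disp}. We have not compared it with the null set of \cite{DH21}.
\end{rem}

\subsection{Background and history}
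Graph expansions reached the kinetic time for linear problems (see \cite{ESY}), and for a nonlinear lattice model at equilibrium in \cite{LS}. Out of equilibrium, the works \cite{BGHS,CG} were followed by \cite{DH21,DH23}, which reach a small multiple of $T_\kin$. The extension in \cite{DH} restarts the expansion many times and records the past in layered diagrams. We know of no other proof of Theorem \ref{main}. Bruned and Clarisse \cite{BC} have recast the counting algorithm of \cite{DH21} as the construction of a Kruskal spanning tree.

Several of our tools are borrowed. Summation of a power series by conformal mapping is classical \cite{Har}. Dyson equations for classical random fields go back to \cite{Wyl,MSR}, and the link between conservation laws and response functions is the theme of \cite{BK}. Chains of bubbles are routinely resummed in physics; for wave turbulence see \cite{RF}. From \cite{LS,DH21} we take vertex by vertex counting. From \cite{DH23,DH} we take the special role of ladders and small gaps, cutting at small gaps, the use of Galilean invariance, and interpolation between two bounds for ladders. The high frequency estimate of Section \ref{sec:lin} is in the spirit of \cite{Bou}.

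\subsection{The difficulty}
There are three obstacles. The Picard series can only be expected to converge on a short kinetic interval. The number of graphs grows factorially, so most of them must gain powers of $L$ in proportion to their size. Finally, chains of interactions with a very small momentum transfer are individually large.

\subsection{The strategy}\mbox{}

\emph{Idea 1: Changing the expansion parameter.} Replace $\alpha$ by $z\alpha$. The kinetic solution is analytic in $z$ near the segment $[0,1]$. We map the unit disc into this neighbourhood by $z=z(\lambda)$, with $z(\lambda_0)=1$ for some $\lambda_0<1$, and expand in $\lambda$. The coefficients turn out to be bounded, so the series at $\lambda_0$ is exponentially accurate on all of $[0,T]$.

\emph{Idea 2: Dyson equations.} The truncated series solves the equation with a nilpotent coupling. Its covariance therefore satisfies a Dyson equation with finitely many terms, and Gronwall's inequality compares this equation with \eqref{wke}. This replaces the analysis of layers and regular couples.

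\emph{Idea 3: A Ward identity.} We treat small momentum transfers as a potential. The response of the density to this potential is small because a constant potential only rotates the phase. This replaces vines and twists. What remains is a greedy counting algorithm with two kinds of steps.

\emph{Idea 4: Differentiating the series.} The derivative of the approximate solution with respect to the data nearly solves the linearized equation. That equation is symplectic, so the inverse of its propagator is controlled too. No second expansion is needed.

Section \ref{sec:prep} reduces the theorem to two propositions. The first is proved in Sections \ref{sec:dyson}--\ref{sec:ward} and the second in Section \ref{sec:lin}.

\section{Preparations for the proof}\label{sec:prep}
\subsection{First reductions}
Let $v=e^{-2i\alpha t\|u\|_2^2/V}u$ and $a_k=e(-t|k|^2)\widehat v(t,k)$. Then \eqref{nls} is the case $z=1$ of
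\begin{equation}\label{aeq}
\partial_ta_k=z\,\mathcal C(a,a,a)_k:=\frac{iz\alpha}V\sum_{k_1-k_2+k_3=k}(1-\one_{x=0}-\one_{x'=0})\,e(t\Omega)\,a_{k_1}\overline{a_{k_2}}a_{k_3}.
\end{equation}
We call $x=k_1-k_2$ and $x'=k_3-k_2$ the \emph{gaps}. Note that $\Omega=-2x\cdot x'$.

For small $h>0$ let
\[
z(\lambda)=-h\log\big(1-(1-e^{-1-1/h})\lambda\big).
\]
This function is holomorphic near the closed unit disc and maps that disc within $O(h)$ of $[0,1]$. Its Taylor coefficients are real, $z(0)=0$, and $z(\lambda_0)=1$ for some $\lambda_0\in(0,1)$. Let $\sum_m\lambda^mb_m$ be the formal solution of \eqref{aeq} with $z=z(\lambda)$ and $\lambda$ real. Thus $b_0=\widehat u(0)$, and $b_m$ is a polynomial of degree at most $2m+1$ in the data and their conjugates. Put
\[
a^{[n]}=\sum_{m\le n}\lambda_0^mb_m .
\]

\subsection{Parameters and notations}
The letters $c$ and $C_0$ denote small and large constants depending only on $(d,\gamma)$. The constant $C$, and those implicit in $\lesssim$, may depend on anything except $L$ and the graph under study. We write $\Lc$ for any power $(\log L)^{C_0}$, and set
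\[
N=\lfloor(\log L)^{41d}\rfloor,\qquad A=d+2,\qquad\beta_*=\max(\alpha,L^{\gamma-1}),\qquad\tau=t/T_\kin .
\]
Note that $\alpha^2T\sim1$. A \emph{ball} has bounded radius and arbitrary centre. A \emph{cell} is a subset of $\Tb$ of diameter at most $1$. For $y\in\Tb$ let $\jb y=1+\operatorname{dist}(y,0)$, and for $\Ec\subset\Lambda$ let $\mf(\Ec)=\#\Ec/V$. Define
\[
p(\sigma)=\sup_{Q,Q'}\mf\{x\in\Lambda\cap Q:2\sigma x\in Q'\},
\]
where $Q$ runs over unit cubes and $Q'$ over cells. The next lemma contains all the arithmetic we need. It is proved in Appendix \ref{app:disp}.

\begin{lem}\label{disp}
We have $p(\sigma)\lesssim\jb\sigma^{-d}$ for $|\sigma|\lesssim L$, and for some $\delta=\delta(d,\gamma)\in(0,1/10]$,
\begin{equation}\label{p1}
\int_0^{2T}\jb\sigma^\delta p(\sigma)^{1-\delta}\,d\sigma\lesssim1 .
\end{equation}
If $\gamma<1$, then also
\begin{equation}\label{p2}
\int_{L\le\sigma\le2T}p\lesssim T^2L^{-4},\qquad\int_{L\le\sigma\le2T}p^{1/2}\lesssim TL^{-3/2}.
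\end{equation}
\end{lem}

A \emph{packet} with parameters $(\xi,y)$ is a function $f(k)=\psi(k-\xi)e(y\cdot k)$, where the bump $\psi$ lies in a bounded subset of $C_c^\infty(\Rb^d)$. By Poisson summation, $V^{-1}\sum_kf(k)$ decays faster than any power of $\jb y$. For $\Ec$ contained in a ball,
\begin{equation}\label{sumx}
V^{-1}\sum_{x\in\Ec}\jb{2\sigma x+y}^{-d-1}\lesssim\min(p(\sigma),\mf(\Ec)).
\end{equation}
Let $\Phi(y')=V^{-1}\sum_kf(k)e(\sigma|k|^2+y'\cdot k)$. Plancherel's theorem, and \eqref{sumx} applied to $|\Phi|^2$, give
\begin{equation}\label{kernel}
\|\Phi\|_{L^2(\Tb)}\lesssim1,\qquad\|\Phi\|_{L^\infty}\lesssim p(\sigma)^{1/2}.
\end{equation}
By considering the largest coordinate of $r$, we have for any interval $I$ and cell $Q'$
\begin{equation}\label{stay}
|\{\sigma\in I:2\sigma r\in Q'\}|\lesssim\min(|I|,|r|^{-1})+|I|/L .
\end{equation}
Define $\beta(r)=\alpha|\{|\sigma|\le T:\operatorname{dist}(2\sigma r,0)\le1\}|$. Two times at which $2\sigma r$ lies in the same cell differ by an element of this set, if they differ by at most $T$. Hence, for $|I|\le2T$,
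\begin{equation}\label{beta1}
\alpha\int_I\jb{2\sigma r+y}^{-d-1}d\sigma\lesssim\beta(r)\lesssim\alpha\min(T,|r|^{-1})+L^{\gamma-1}.
\end{equation}
Since $\min(p,\mf)\le p^{1-\delta}\mf^\delta$, the bound \eqref{p1} gives, for $\Ec$ contained in a ball,
\begin{equation}\label{beta2}
V^{-1}\sum_{x\in\Ec}\beta(x)\lesssim\alpha\,\mf(\Ec)^\delta .
\end{equation}

Fix a real bump $\psi$ with $\sum_{\xi\in\Zb^d}\psi(k-\xi)^2=1$. A function $F$ on $\Lambda$ is expanded in packets by
\begin{equation}\label{inv}
F(k)=\sum_\xi\int_\Tb\psi(k-\xi)e(y\cdot k)F_{\xi,y}\,dy,\qquad F_{\xi,y}=V^{-1}\sum_k\psi(k-\xi)e(-y\cdot k)F(k).
\end{equation}
The same holds for functions on $\Rb^d$, with an integral in $k$ and with $y\in\Rb^d$. Let $Z_s$ be the space of functions on $\Rb^d$ with norm $\sup\jb\xi^s\jb y^{A+1}|F_{\xi,y}|$. It contains $\jb k^{-s}$ and all Schwartz functions.

\subsection{The kinetic equation with two couplings}
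Define
\begin{align*}
\Gc[f](k)&=\int_\Rb\int e(\sigma\Omega)f_1f_2f_3\,dk_1dk_3\,d\sigma,\\
\Dc^\pm[f](k)&=\int_0^\infty\!\!\int e(\pm\sigma\Omega)(f_1f_3-f_2f_3-f_1f_2)\,dk_1dk_3\,d\sigma .
\end{align*}
The right side of \eqref{wke} is $\Gc[\varphi]+(\Dc^++\Dc^-)[\varphi]\varphi$. For $i,j\in\{1,2\}$ consider the system
\begin{equation}\label{two}
\partial_\tau\varphi_{ij}=z_iz_j\Gc[\varphi_{ij}]+\big(z_i^2\Dc^+[\varphi_{ii}]+z_j^2\Dc^-[\varphi_{jj}]\big)\varphi_{ij},\qquad\varphi_{ij}(0)=f .
\end{equation}
When $z_1=z_2=1$ and $f=\varphi_\ini$, every $\varphi_{ij}$ equals $\varphi$.

\begin{lem}\label{kin}
Let $s>d$. For $(z_1,z_2)$ in a complex neighbourhood of $[0,1]^2$, and $f$ in a neighbourhood $\mathcal U$ of $\varphi_\ini$ in $Z_s$, the system \eqref{two} has a solution on $[0,\tau_*]$. It is holomorphic in $(z_1,z_2)$ and uniformly bounded in $Z_s$, together with each of its $\tau$ derivatives.
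\end{lem}
The proof is in Appendix \ref{app:kin}. For small $h$ we may substitute $z_j=z(\lambda_j)$ and write $\varphi_{12}=\sum\lambda_1^m\lambda_2^{m'}\varphi^{m,m'}$. By Cauchy's estimates the $Z_s$ norms of the coefficients are summable.

\subsection{The main estimates and proof of Theorem \ref{main}}
\begin{prop}\label{cov}
Let $s>d$, and let $h$ be small depending on $s$. Suppose the data have a spectrum $0\le f\in\mathcal U$ in place of $\varphi_\ini$. For large $L$, uniformly in $f$, $k$ and $t\in[0,T]$,
\[
\sum_{m+m'\le2N}\big|\Eb\,b_{m,k}(t)\overline{b_{m',k}(t)}-\varphi^{m,m'}(\tau,k)\big|\le L^{-c}\jb k^{-s}.
\]
In particular $\Eb|b_{m,k}(t)|^2\lesssim\jb k^{-s}$ for $m\le N$.
\end{prop}
We fix $h$ small enough for both $s=4d$ and $s=42d$.
\begin{prop}\label{stab}
On an event of probability at least $1-e^{-N/(\log N)^2}$, \eqref{nls} has a smooth solution on $[0,T]$, and $\big||\widehat u(t,k)|-|a^{[N]}_k(t)|\big|\le L^{-1}$ for all $t$ and $k$.
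\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak F$ be this event. Its probability is large enough. By conservation of mass, its complement contributes $O(L^{-1})$ to $\Eb|\widehat u|^2$. Let $n=\lfloor(\log L)^2\rfloor$. Proposition \ref{cov} gives
\[
\Eb|a^{[N]}_k-a^{[n]}_k|^2\lesssim\lambda_0^{2n},\qquad\Eb|a^{[n]}_k|^2=\varphi(\tau,k)+O(L^{-c}).
\]
A polynomial $P$ of degree $D$ in Gaussian variables satisfies $\|P\|_{L^4}\le3^{D/2}\|P\|_{L^2}$, by hypercontractivity \cite[Ch.~5]{Jan}. Hence $\Eb\,\one_{\mathfrak F^c}|a^{[n]}_k|^2\lesssim9^n\,\mathbb P(\mathfrak F^c)^{1/2}\le L^{-1}$. These bounds and Proposition \ref{stab} prove the theorem.
\end{proof}

\section{Dyson equations}\label{sec:dyson}
\subsection{Exceptional gaps}
For a small $\kappa=\kappa(d,\gamma)>0$, let
\[
\Sc=\{r\in\Lambda:\beta(r)\ge L^{-\kappa}\},\qquad\mf_*=\sup_Q\mf(\Sc\cap Q),\qquad\bar\beta(r)=\max(1,\alpha/|r|).
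\]
The set $\Sc$ is symmetric and contains $0$. By \eqref{beta2} we have $\mf_*L^{-\kappa}\lesssim\alpha\mf_*^\delta$, so $\mf_*\lesssim\alpha^{1+\delta/2}$. If $\gamma<1$, then \eqref{beta1} gives $|r|\lesssim\alpha L^\kappa$ on $\Sc$. Set
\[
(\varpi,\nu)=(\alpha^2L^{4\kappa},1)\ \text{ if }\gamma<1,\qquad(\varpi,\nu)=(\alpha^{\delta/2},\delta/4)\ \text{ if }\gamma=1 .
\]
Then $\varpi\le\beta_*L^{-\kappa}$. Since $d\ge3$, for every unit cube $Q$,
\begin{equation}\label{varpi}
\alpha T\mf_*+\frac{\alpha T}V\sum_{0\ne r\in\Sc\cap Q}\bar\beta(r)^3\lesssim\varpi .
\end{equation}
We split the coefficient in \eqref{aeq} as
\[
\epsilon+\one_{\Sc\setminus0}(x)+\one_{\Sc\setminus0}(x'),\qquad\epsilon=1-\one_\Sc(x)-\one_\Sc(x').
\]
If $\epsilon\ne0$, then either both gaps lie in $\Sc$ or neither does. The other two terms describe a potential generated by the Fourier modes $r\in\Sc\setminus0$ of the density $|v|^2$.

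\subsection{Graphs}
Let $\Ac$ be the algebra of polynomials in $\lambda_1,\lambda_2$ modulo monomials of degree greater than $2N$. Put $z_j=z(\lambda_j)$, $a^j=\sum\lambda_j^mb_m$ and $\bar a^j=\sum\lambda_j^m\overline{b_m}$. We must estimate
\[
C_{ij}(t,t',k)=\Eb\,a^i_k(t)\bar a^j_k(t').
\]
Picard iteration and Wick's formula write this as a sum of graphs, by the following rules. The sum is finite because $z_j$ is nilpotent.
\begin{itemize}
\item A \emph{collision vertex} has three input legs, one output leg, and the factor $\pm iz_j\alpha\epsilon/V$.
\item A \emph{link} runs from a \emph{density vertex}, with two inputs, to a \emph{potential vertex}, with one input and one output. These two vertices have the same time. The link carries a momentum $r\in\Sc\setminus0$ and the factor $\pm2iz_j\alpha/V$.
\item A leg at time $t$ has a momentum $k$, a sign, and the factor $e(\pm t|k|^2)$. The sign is $+$ for an input $a$ or an output $\bar a$, and $-$ otherwise. Momentum is conserved at each vertex, and vertex times are integrated over $[0,T]$.
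\item An \emph{edge} joins two legs of opposite signs and equal momenta. A \emph{retarded} edge joins an output at time $t'$ to an input at time $t$ with the same index $j$, and carries $\one_{t>t'}$. A \emph{covariance} edge joins two inputs and carries $f(k)$.
\end{itemize}
Legs are labelled, so each graph occurs exactly once. A graph has two terminals, of signs $+$ and $-$, at times $t$ and $t'$. For $C_{ij}$ both are inputs. Graphs with one input and one output terminal define the response functions $R_j$ and $\bar R_j$. We collect $C_{ij},R_j,\bar R_j$ in a matrix kernel $G(t,t',k)$, and let $G^0$ be the contribution of a single edge. All graphs are \emph{causal}: following retarded edges and links forward from any vertex leads to an input terminal.

Let $\Sigma$ be the sum of the graphs, with their terminal edges removed, in which no single edge separates the terminals. Then
\begin{equation}\label{dyson}
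G=G^0+G^0\Sigma G=G^0+G\Sigma G^0 .
\end{equation}
Products are compositions in time at fixed $k$.

Next fix $j$, $r\in\Sc\setminus0$ and a time $t_0$. Let $G'$ be the sum of the graphs with one extra potential vertex $\Vc$, which has time $t_0$ and factor $\pm i$ and receives the momentum $r$ from outside. We require that no single link separate $\Vc$ from the terminals. The terminals now have momenta $k+r$ and $k$, and we call such a kernel an \emph{$r$-kernel}. With $C'$ the entry of $G'$ between two inputs, put
\begin{equation}\label{chi}
\chi_r(t,t_0)=V^{-1}\sum_ke\big(t(|k+r|^2-|k|^2)\big)C'(t,t,k),\qquad W_r=2z_j\alpha\sum_{n\ge0}(2z_j\alpha\chi_r)^n .
\end{equation}
Powers are compositions in time, and $\chi_r$ vanishes for $t<t_0$.

We \emph{close} a graph of $\Sigma$ by joining its two free legs by a \emph{closing edge}.

\begin{lem}\label{reduced}
The kernel $\Sigma$ is a sum over reduced graphs, in which edges carry $G$ and links carry $W_r$ in place of $2z_j\alpha$. Moreover
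\begin{equation}\label{bs}
G'=G\Vc G+G\,\Sigma'[G']\,G,
\end{equation}
where $\Sigma'[E]$ is a sum over reduced graphs in which one edge carries $E$. Closed reduced graphs have the following properties.
\begin{enumerate}
\item No cut consists of just two edges.
\item Let $Z$ be a connected set of vertices which does not contain the closing edge and is joined to the rest only by links. Then there are at least two such links, and at least one leaves $Z$. If there are exactly two and $Z$ does not contain the edge $E$, both leave $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Every cut contains an even number of edges, as one sees by counting signs. A cut consisting of one link either forces its momentum to vanish or separates $\Vc$ from the terminals. Both cases are excluded, so every cut has at least two lines.

Place an auxiliary vertex on the closing edge. Call a proper subset of the other vertices an \emph{insertion} if it is attached to the rest by exactly two edges, or by one entering and one leaving link. In the second case we require that it not contain $\Vc$.

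Suppose two insertions overlap and neither contains the other. Their intersection, their two differences and the complement of their union each have at least two boundary lines. So these four sets form a cycle of four lines, and by parity the lines are all of one kind. The union is then an insertion; it is proper because no single edge separates the terminals.

Hence maximal insertions are disjoint. Collapsing them gives a unique graph without insertions, and we call this graph reduced. The insertions on an edge sum to $G$, or to $G'$ if they contain $\Vc$. Those on a link are chains of the blocks $\chi_r$ and sum to $W_r$. Identity \eqref{bs} follows by locating $\Vc$ along the chain $G=\sum G^0(\Sigma G^0)^n$. Properties (1) and (2) express causality and the absence of insertions.
\end{proof}

The closing edge and the edge $E$ are called \emph{marked}. Without links, the only closed reduced graph with two vertices is the \emph{melon}, a quadruple edge. The only one with three vertices is the \emph{triangle}, formed by three double edges. Let $\Mcal$ and $\Tc$ be their contributions with every $\epsilon$ replaced by $1$. If $\gamma=1$ we set $\Tc=0$ instead. Define the remainders by
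\[
\Sigma=\Mcal+\Tc+\Sigma_\rest,\qquad\Sigma'[E]=\Mcal'[E]+\Tc'[E]+\Sigma'_\rest[E].
\]

Finally, put $e_0(k)=e(t_0(|k|^2-|k+r|^2))$, and for a kernel $F$ define the $r$-kernel
\begin{equation}\label{partial}
\partial F(t,t',k)=ie_0(k)\big[\one_{t>t_0}F(t,t',k)-\one_{t'>t_0}F(t,t',k+r)\big].
\end{equation}
This is the commutator of $F$ with a phase rotation that is switched on at time $t_0$.

\subsection{Norms and the bootstrap hypothesis}
An \emph{atom} is a function $e(\omega t+\omega't')\one_I(t)\one_{I'}(t')$ on $[0,T]^2$, possibly restricted to one of the sets $t<t'$, $t=t'$, $t>t'$. Here $I,I'$ are intervals or points. Let $X$ be the space of superpositions of atoms, normed by the least total mass. It is an algebra, and its norm dominates the supremum. A smooth function of $(t/T,t'/T)$ has bounded norm.

Fix $\zeta\in[0,1]$. For any norm, we measure an $\Ac$-valued quantity $\sum\lambda_1^m\lambda_2^{m'}F^{m,m'}$ by $\sum\zeta^{m+m'}\|F^{m,m'}\|$. This is submultiplicative, and $\|z_j\|\lesssim1$. Using \eqref{inv}, define
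\[
\|G\|_X=\sup_{\xi,y}\jb y^A\big(\jb\xi^s\|C_{\xi,y}\|_X+\|R_{\xi,y}\|_X+\|\bar R_{\xi,y}\|_X\big).
\]
We write $|G(t,t')|$ for the corresponding norm at fixed times, and $\|G\|_\infty$ for its supremum. For self-energies, the weight $\jb\xi^s$ goes on the entry between two outputs. For $r$-kernels we first divide by $e_0(k)$, and then replace $A$ by $A-\nu$ and $\jb\xi$ by $\min(\jb\xi,\jb{\xi+r})$.

Freezing one variable in each of two atoms and multiplying gives an atom. Hence, for any kernel $S$ of self-energy type,
\begin{equation}\label{L1}
\|F_1SF_2\|_X\lesssim\|F_1\|_X\|F_2\|_X\iint|S(t_1,t_2)|\,dt_1dt_2 .
\end{equation}
Translating a packet by $r$ changes it by $\min(1,|r|\jb y)$ times a sum of two packets. Therefore
\begin{equation}\label{shift}
\big|e_0\cdot\big(F(\cdot+r)-F\big)\big|\lesssim\min(1,|r|)^\nu\,|F| .
\end{equation}

Let $\varepsilon_r=\min(1,|r|)^\nu+\beta_*L^{-c_1}$, where $c_1=c_1(d,\gamma)>0$ will be fixed in Section \ref{sec:ward}. Our bootstrap hypothesis is that, for all $j,r,t,t_0$,
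\begin{equation}\label{boot}
\|G\|_X\le K,\qquad\|\chi_r(t,t_0)\|\le K'\varepsilon_r\jb{2(t-t_0)r}^{\nu-A}.
\end{equation}

\begin{lem}\label{linkbound}
Under \eqref{boot}, $W_r(t,t')$ is dominated by a positive measure in the delay $\sigma=t-t'\in[0,T]$. This measure gives mass at most $C\alpha\jb y^{\nu-A}$ to the set where $2\sigma r$ lies in a cell at $y$.
\end{lem}
\begin{proof}
We have $|r|\gtrsim1/L$, $\beta_*\alpha\min(T,L)\lesssim1$ and $\alpha T/L\lesssim1$. In particular $\varepsilon_r\alpha\min(T,|r|^{-1})=o(1)$. Multiply the majorant of $\alpha\chi_r$ by $e^{-M\sigma/T}$, and apply \eqref{stay} on intervals of length $T/M$. The mass of a cell at $y$ is then at most $CK'(o(1)+M^{-1})\jb y^{\nu-A}$. The weight $\jb y^{\nu-A}$ is stable under convolution, up to a constant. So the series \eqref{chi} converges geometrically once $M$ is a large constant.
\end{proof}

The main estimate for graphs is the following. It is proved in Section \ref{sec:graph}.
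\begin{prop}\label{graph}
Assume \eqref{boot} and $\|F_1\|_X,\|F_2\|_X\le K$. For large $L$,
\[
\|F_1\Sigma_\rest F_2\|_X\le L^{-c},\qquad\|G\Sigma'_\rest[E]G\|_X\le\beta_*L^{-c}\|E\|_X,\qquad\|G(\partial\Sigma_\rest)G\|_X\le\beta_*L^{-c}.
\]
The exponent $c$ does not depend on $c_1,K,K'$ or $s$.
\end{prop}

\subsection{Reduction to packets}\label{sec:packet}
Consider the contribution of one reduced graph $\Gamma$, with $|\Gamma|$ vertices, to a coefficient $(F_1\Sigma F_2)_{\xi,y}$. It is the value of the closed graph whose closing edge carries $F_1$, $F_2$ and the packet $\psi(k-\xi)e(-y\cdot k)$. Expand all kernels in packets and atoms. Each edge then carries a packet with parameters $(\xi_e,y_e)$ and an atom. The closing edge carries two atoms, which contain the external times. The same applies to $\Sigma'$ and $\partial\Sigma$, except that the momentum may jump by $r$ along a marked edge.

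\emph{Summation in $\xi_e$.} The covariance edges have summable weights $\jb{\xi_e}^{-s}$. By causality the cubes of the retarded edges can be determined one after another, with $O(1)$ choices each. If both terminals are inputs, the momentum of either one is a signed sum of covariance momenta. This produces the weight $\jb\xi^{-s}$. For an $r$-kernel the jump affects at most one of the two sums, which produces the weight in its norm. The total cost is $C^{|\Gamma|}$.

\emph{Galilean invariance.} Freeze the momenta $r_p$ and the times of all links. The amplitude then factors over the components $H$ of $\Gamma$ with its links deleted. Translate all momenta in $H$ by $\mathbf h\in\Lambda$. Gaps and phases at collision vertices do not change. Apart from translating the bumps, the effect is a factor $e(\mathbf h\cdot Y_H)$, where
\begin{equation}\label{YH}
Y_H=\sum_{e\subset H}y_e+2\sum_{\text{link ends in }H}\pm\,t_{\rm end}\,r_p .
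\end{equation}
There are also terms $\pm2t_0r$ from marked edges, which cancel in $\sum_HY_H$.

Take for $\mathbf h$ a generator of $\Lambda$. Then $L(1-e(\mathbf h\cdot Y_H))$ times the amplitude is a sum of $O(|\Gamma|)$ amplitudes in which one bump is replaced by a difference quotient. We may iterate this. So \emph{any bound that is uniform over packets improves by the factor} $C^{|\Gamma|}\prod_H\jb{Y_H}^{-4A}$.

\emph{Summation in $y_e$.} From this factor we extract $\jb{\sum_HY_H}^{-2A}$ and keep $\prod_H\jb{Y_H}^{-2A}$. Here
\[
\sum_HY_H=\sum_ey_e+2\sum_p\pm\sigma_pr_p,
\]
with $\sigma_p$ the delays of the links. Integrate in the $y_e$, and in the $\sigma_p$ using Lemma \ref{linkbound}. This gives $C^{|\Gamma|}\jb y^{\nu-A}$, times one factor $\alpha$ per link. That is the weight required for $r$-kernels.

The stronger weight $\jb y^{-A}$ is free when there are no links. Otherwise it costs one factor $\sup\jb{2\sum\pm\sigma_pr_p}^\nu$. This is $O(NL^\kappa/\alpha)$ if $\gamma<1$ and $O(L^\nu)$ if $\gamma=1$. In both cases
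\begin{equation}\label{tame}
\varpi\,\sup\jb{2\textstyle\sum\pm\sigma_pr_p}^\nu\le L^{-\kappa}.
\end{equation}

\subsection{The melon and the triangle}
\begin{lem}\label{melon}
The kernels $\Mcal$ and $\Mcal'$ are bounded at times $(t_1,t_2)$ by $C\alpha^2p(t_1-t_2)$ times the product of the norms of their edges at these times. For $\Tc$ and $\Tc'$, with vertex times $t_1\le t_2\le t_3$, the integrand obeys the same bound with the factor $C\alpha^3p(t_2-t_1)^{1/2}p(t_3-t_2)^{1/2}$.
\end{lem}
\begin{proof}
We may assume that the edges carry packets. In physical space each edge is, in modulus, a function $\Phi$ as in \eqref{kernel}. The closed melon is at most $\alpha^2\int|\Phi_1\Phi_2\Phi_3\Phi_4|$. By Young's inequality the closed triangle is at most $\alpha^3\|\Phi_1\Phi_2\|_2\|\Phi_3\Phi_4\|_2\|\Phi_5\Phi_6\|_1$. Now use \eqref{kernel}.
\end{proof}

Suppose the sums over the gaps in the melon are replaced by integrals. Integrating first in $x'$ then gives the same bound with $\jb\sigma^{-d}$ in place of $p$, for any $A>d$. Consequently $\Gc:Z_s\to Z_s$ and $\Dc^\pm:Z_s\to Z_0$ are bounded polynomial maps.

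Let $\Sigma^\kin$ be $2\alpha^2\dirac(t-t')$ times the matrix with entries $z_iz_j\Gc[\varphi_{ij}]$ and $z_j^2\Dc^\pm[\varphi_{jj}]$. Let $G^\kin$ solve \eqref{dyson} with this self-energy. By Duhamel's formula,
\[
R_j^\kin(t,t')=\one_{t>t'}\exp\Big(z_j^2\int_{\tau'}^\tau\Dc^+[\varphi_{jj}]\Big),\qquad C_{ij}^\kin(t,t')=R_i^\kin(t,t')\varphi_{ij}(\tau')\quad(t>t').
\]
There are symmetric formulas for $t<t'$, and $C^\kin_{ij}(t,t)=\varphi_{ij}(\tau)$. By Lemma \ref{kin}, $G^\kin$ is smooth in $(\tau,\tau')$ on each side of the diagonal, and $\|G^\kin\|_X\lesssim1$.

\begin{lem}\label{limit}
We have $\|G^\kin(\Mcal[G^\kin]-\Sigma^\kin)F\|_\infty\le L^{-c}\|F\|_\infty$.
\end{lem}
\begin{proof}
Let $t_1,t_2$ be the times in the middle factor, $\sigma=t_1-t_2$ and $\sigma_0=\alpha^{-1/4}$. By \eqref{p1}, the region $|\sigma|>\sigma_0$ contributes $O(\sigma_0^{-\delta})$. At a cost $O(\sigma_0/T)$ we discard the $t_2$ within $\sigma_0$ of $0$, $t$ or $T$. At the same cost we replace $t_1$ by $t_2$ in all smooth factors.

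The covariance edges now carry $\varphi_{ij}(\tau_2)$, and the retarded edges carry $\one_{\pm\sigma>0}$. Each term of $\Gc$ and $\Dc^\pm$ arises from two pairings, with the sign written in its definition. So we obtain $\Sigma^\kin$ if the sums over the gaps can be replaced by integrals.

Expand in packets on $\Rb^d$. Suppose first that the four cubes lie within $\sigma_0$ of one another. Then the summand has gradient $O(\sigma_0^2+\sum|y_e|)$, and the error in $L^1(|\sigma|\le\sigma_0)$ is $O(\sigma_0^3L^{-1}\prod\jb{y_e})$. The norm of $Z_s$ has a spare power of $\jb y$ to absorb the last factor.

Otherwise one gap, say $x$, has size $\gtrsim\sigma_0$. Sum or integrate in $x'$ and use \eqref{stay}. Both expressions are then $O(\sigma_0^{-1}+\sigma_0/L)$ in $L^1(|\sigma|\le\sigma_0)$.
\end{proof}

\section{Counting estimates}\label{sec:count}
Let $H$ be a connected $4$-regular multigraph with $n\ge1$ vertices. Each vertex has two legs of each sign. A \emph{decoration} gives each leg a momentum in a prescribed ball. The signed momenta must sum to zero at each vertex, and to a prescribed vector on the two ends of each edge. Define
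\[
\Nc(H)=\sup\ (\alpha T)^nV^{-n-1}\#\{\text{decorations with }\epsilon_v\ne0\text{ and }|\Omega_v-\omega_v|\le T^{-1}\text{ for all }v\}.
\]
The supremum is over the real numbers $\omega_v$ and all prescribed data.

\begin{lem}\label{onevertex}
Consider one vertex, with the constraint $|\Omega-\omega|\le T^{-1}$.
\begin{enumerate}
\item If two legs of opposite signs are given, with gap $x$, there are $O(V\beta(x)/\alpha T)$ choices for the other two.
\item If two legs of the same sign are given, there are $O(V\min(\alpha^\delta,\beta_*)/\alpha T)$ choices.
\item If one leg is given and one gap is restricted to a set $\Ec$, there are $O(V^2\mf(\Ec)^\delta/T)$ choices.
\end{enumerate}
\end{lem}
\begin{proof}
Majorize the constraint by $T^{-1}\int\phi(\sigma/T)e(\sigma(\Omega-\omega))\,d\sigma$, with a suitable $\phi$ supported in $[-1,1]$. Majorize the ball by a bump. In case (1), $\Omega=-2x\cdot x'$, and we use \eqref{beta1}. Summing over $x\in\Ec$ with \eqref{beta2} gives (3). In case (2), $\Omega=\pm2|k-k_0|^2+\text{const}$. By \eqref{kernel} it suffices to bound $\alpha\int_0^Tp(2\sigma)^{1/2}d\sigma$. This is $O(\alpha^\delta)$ by Cauchy--Schwarz and \eqref{p1}. For $\gamma<1$ it is $O(\beta_*)$ by \eqref{p2}.
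\end{proof}

\subsection{The algorithm}
We take $H$ apart in steps. Each step deletes a vertex with its edges, then all bridges, and then all isolated vertices.

The first vertex is arbitrary. After that we delete a vertex of degree $2$ if there is one; this is a \emph{2-step}. Otherwise we delete a vertex of degree $3$; this is a \emph{3-step}. A vertex of degree $3$ is \emph{paired} if it is joined by at least two edges to another vertex of degree $3$. In a 3-step we choose an unpaired vertex whenever possible. The first step counts as a 2-step if its vertex is a cut vertex or has a loop, and as a 3-step otherwise.

Let $\mathsf s_2$ and $\mathsf s_3$ be the numbers of steps of each kind, and $\mathsf s_0$ the number of isolated vertices removed. In a bridgeless graph, a vertex of degree at most $3$ is not a cut vertex. So a 3-step lowers the cycle rank by $2$ and a 2-step lowers it by $1$, while the first step lowers it by one more. Thus $n+1=1+2\mathsf s_3+\mathsf s_2$. Since $n=\mathsf s_0+\mathsf s_2+\mathsf s_3$, we get $\mathsf s_0=\mathsf s_3$.

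To count decorations, choose the momenta of the edges as they are deleted. The momentum of a bridge is determined by conservation. At the first step we begin by choosing one leg freely; if that step is a 2-step, this determines a second leg.

By Lemma \ref{onevertex}, a 3-step contributes $O(\alpha)$ to $\Nc(H)$. An isolated vertex contributes $\alpha T\sim\alpha^{-1}$. A 2-step contributes $O(L^{-\kappa})$. Indeed, if the given gap lies in $\Sc$, then so does the other one, and \eqref{varpi} applies. Hence
\begin{equation}\label{Nbound}
\Nc(H)\le C^nL^{-\kappa\mathsf s_2}.
\end{equation}

\subsection{Rigidity}
A \emph{rung} is a pair of vertices joined by at least two edges. A rung $vw$ is \emph{inner} if there are rungs $v'w'$ and $v''w''$, with all six vertices distinct, and edges $vv',ww',vv'',ww''$. These four edges are its \emph{rails}.

\begin{prop}\label{rigid}
Let $\mathsf t$ be the number of pairs of vertices joined by at least three edges, and $\Theta=1+\mathsf s_2+\mathsf t$. At most $C_0\Theta$ vertices of $H$ lie outside inner rungs. If $\mathsf t=0$, the last step is a 2-step.
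\end{prop}
\begin{proof}
Consider a step that deletes $v$ from some component. Contract each $2$-edge-connected piece of the rest of this component to a node. The bridges then form a forest. Call a node trivial if it is a single vertex without a loop, and let $f$ be the number of nontrivial nodes. The component had no bridge, so every leaf or isolated node of the forest is adjacent to $v$. In particular there are at most four leaves, and at most two nodes of degree greater than $2$.

Suppose $f=0$ in a 3-step. The forest is then a tree whose vertices had degree at least $3$. Two leaves would need at least four edges to $v$, or six at the first step. So the tree is a single vertex, joined to $v$ by at least three edges. The last step has $f=0$, and this proves the final claim. Each step changes the number of components by $f-1$. Hence $\sum(f-1)=-1$, and so $\sum(f-1)_+\le\Theta$.

Call a step \emph{plain} if it is a 3-step other than the first step, has $f=1$, and leaves no vertex of degree $2$. There are $O(\Theta)$ other steps, and their values of $f$ add up to $O(\Theta)$. Each of them creates $O(1+f)$ vertices of degree $2$, and isolates $O(1)$ vertices of higher degree. So together they isolate $O(\Theta)$ vertices.

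In a plain step, either the forest is a single node or it has a trivial leaf $w$. In the second case $w$ is paired with $v$, and the third edge of $v$ goes to the only other leaf. There are no further nodes, since they would have been vertices of degree $2$. We call this a \emph{rung step}. It isolates $w$ and nothing else.

Since $\mathsf s_0=\mathsf s_3$, all but $O(\Theta)$ steps are rung steps. Call a rung step \emph{good} if the next step is also a rung step. All but $O(\Theta)$ vertices are removed in good steps.

Let a good step remove $vw$, together with the edges $vv'$ and $ww'$. No vertex of degree $2$ appears. So $v'\ne w'$, and both drop from degree $4$ to degree $3$. By our rule, every vertex of degree $3$ is paired both before and after this step. The partner of $v'$ cannot have had degree $3$ before, for it would then have two partners. So $v'w'$ is a rung. If it is later removed by a good step, it is an inner rung. Distinct good steps give disjoint rungs $v'w'$, and the result follows.
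\end{proof}

\subsection{A sharper bound}
The Ward identity will require a gain strictly better than $\beta_*$.

\begin{prop}\label{sharp}
Let $\gamma<1$, and let $H$ have no cut of two edges. If $H$ is simple, assume that its edges join legs of opposite signs. If $n\ge4$, then $\Nc(H)\le\Lc^n\beta_*L^{-c}$. The same bound holds for $n=2,3$ if the conditions $\epsilon_v\neq0$ are replaced by the condition that some gap lies in $\Sc$.
\end{prop}
\begin{proof}
There are no loops or cut vertices, and for $n\ge3$ there are no triple edges. Let $\eta$ be a small negative power of $L$.

\emph{Case 1: some gap has size at most $\eta$.} Fix the vertex with the smallest gap and the dyadic size $R$ of this gap, and start there. By \eqref{beta1} and \eqref{beta2}, the first step gains a factor
\[
\min(R^\delta,\,R^2+R^3T/L)\quad\text{if }R>0,\qquad TL^{-3}\quad\text{if }R=0 .
\]
For $n=2$ this suffices, since then $R\lesssim\alpha L^\kappa$. For $n\ge3$ the last step is a 2-step, and for $n=3$ it is the only one. It contributes $O(\alpha\min(T,R^{-1})+\beta_*)$. The product of the two factors is $O(\beta_*R)$ if $0<R\le L/T$, and $O(\beta_*R^\delta)$ if $R>L/T$. If $R=0$ it is $O(L^{3\gamma-3})$. All three are acceptable.

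\emph{Case 2: all gaps exceed $\eta$.} Then $n\ge4$, and each 2-step contributes $O(\beta_*/\eta)$. So two 2-steps suffice.

If $H$ has a double edge, start at one of its ends. The rest of the graph is bridgeless, so the next step is a 2-step. It is not the last one, because the cycle rank before it is $n-2\ge2$.

Suppose $H$ is simple and only the last step is a 2-step. All earlier steps then have $f=1$. A trivial leaf would need a double edge, so they delete no bridges and isolate no vertices. The last step acts on a cycle, all of whose vertices got degree $2$ in the preceding 3-step. This cycle is therefore a triangle. Hence $\mathsf s_3=\mathsf s_0=2$, and $H$ is the complete graph on five vertices.

In this last case orient the edges by their signs. All out-degrees equal $2$, so there is a directed triangle $w_1w_2w_3$. Let $r_i$ be the gap between the two edges of the triangle at $w_i$. By symmetry assume $|r_1|\ge|r_2|$, and put $\eta'=\eta^{2/\delta}$.

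If $r_2$ lies within $\eta'$ of the line $\Rb r_1$, delete $w_1$ and then $w_2$. Lemma \ref{onevertex}(3) gains $\eta^2$, and the total is $O(\beta_*\eta)$.

Otherwise delete the two vertices outside the triangle first. The remaining free momentum $k$ satisfies $\Omega_{w_i}=\pm2r_i\cdot k+\text{const}$. This confines two orthogonal components of $k$ to intervals of length $O(1/T\eta')$. The total is then
\[
O\big(\alpha T(1/T\eta'+1/L)^2\big)=O\big(\beta_*\eta'^{-2}(T^{-1}+L^{-1})\big).\qedhere
\]
\end{proof}

\section{Ladders, links and proof of Proposition \ref{graph}}\label{sec:graph}
Let $\Gamma$ be a closed reduced graph other than the melon, with packets and atoms on its edges. In defining its inner rungs we require that the six vertices be collision vertices and that none of the ten edges be marked.

Counting degrees shows that inner rungs are disjoint and line up in maximal chains. We call these chains \emph{ladders}. Since $\Gamma$ has a marked edge, each ladder lies between two distinct rungs that are not inner. Let $m_1,m_2,\dots$ be the lengths of the ladders, $m=\sum m_j$, and $\rho$ the number of vertices outside inner rungs. There are at most $\rho$ ladders. There are at most $(C_0\rho)^{C_0\rho}C_0^m$ graphs with given $\rho$ and $(m_j)$.

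\subsection{One rung}
Fix the times of an inner rung $vw$, and put $\sigma=t_v-t_w$. Sum over the momenta on its double edge, including the two packets, the phases at $v$ and $w$, and the factor $V^{-2}\epsilon_v\epsilon_w$. The result is a matrix $U$, indexed by the momenta on the left and right pairs of rails. These range over balls.

\begin{lem}\label{rung}
We have $\|U\|_{\ell^2\to\ell^2}\lesssim p(\sigma)+\mf_*^2$. Moreover, let $q$ be the total momentum passed from $v$ to $w$. The entries of $U$ are bounded by $V^{-1}\mu(q)$, where $V^{-1}\sum_q\mu(q)\lesssim p(\sigma)^{1/2}+\mf_*$.
\end{lem}
\begin{proof}
If $\epsilon_v=\epsilon_w=1$, we may take for $\mu(q)$ the modulus of a Fourier coefficient of $\Phi_1\Phi_2$. Then Cauchy--Schwarz, Plancherel and \eqref{kernel} give the second claim. Each gap is either $\pm q$ or a translate of plus or minus the summed momentum. So the other terms of $\epsilon_v\epsilon_w$ add $O(\one_\Sc(q)+\mf_*)$ to $\mu(q)$.

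For the first claim, fix the total momentum $Q$ that flows along the two rails; it is conserved. Let $k,k'$ be the momenta on the two rails at $v$. The phase is $\sigma\Omega_v+t_w(\Omega_v+\Omega_w)$. Its last term is a function of $k$ plus a function of $k'$, and can be dropped.

A gap at $v$ and a gap at $w$ either agree up to sign and a shift by $0$ or $\pm Q$, or else they determine all momenta once $k$, or $k'$, is given. Expand $\epsilon_v\epsilon_w$. By Schur's test, the terms that restrict two gaps of the second kind have norm $O(\mf_*^2)$. Every other term is a bounded function $g(x)$ of one gap, which by symmetry we take at $v$.

If $x=\pm(k-k')$, sum over the other gap. The entries are $O(V^{-1}\jb{2\sigma(k-k')+y}^{-d-1})$ for a fixed $y$, and Schur's test with \eqref{sumx} applies.

Otherwise the double edge carries the momenta $k\pm x$ and $k'\pm x$, and $\Omega_v$ equals $\pm2x\cdot(k-k')$ plus a function of $x$. Separate the variables in the bumps by Fourier expansion. Up to diagonal unitary factors, the matrix becomes
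\[
V^{-2}\sum_xg(x)\,f_x(k)\overline{f_x(k')},\qquad f_x(k)=\psi(k-\xi)e(\pm2\sigma x\cdot k),
\]
with a new bounded $g$ and possibly different bumps in $k$ and $k'$. By \eqref{sumx}, the Gram matrix of the $f_x$ has norm $O(V^2p(\sigma))$. This gives the bound.
\end{proof}

\subsection{Two bounds for the components}
Freeze the links. Let $P$ be their number and $H_1,\dots,H_J$ the components. Put $P'=P-J+1$. We give the factor $V^{-n_i-1}$ to a component with $n_i$ collision vertices, and the remaining factor $V^{-P'}$ to the links. Let $\mathrm{Amp}$ be the product of the amplitudes of the components.

Let $\phi$ be a bump equal to $1$ on $[-1,1]$. Split every inner rung, except the first of each ladder, into a \emph{short} part with the factor $\phi(\alpha\sigma)$ and a \emph{long} part with the factor $1-\phi(\alpha\sigma)$. Fix one such choice, with $m'$ long rungs.

Form $H_i'$ from $H_i$ by erasing the ends of links and the short rungs, and joining the edges through them. If no vertex remains, set $\Nc(H_i')=1$. Each ladder keeps an inner rung. So shortening it creates no multiple edge and does not change which of the remaining rungs are inner. It also creates no cut of two edges, since such a cut cannot separate the two vertices of a rung of the ladder.

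\begin{lem}\label{twobounds}
We have
\begin{align}
\|\mathrm{Amp}\|_X&\le C^m\Lc^{\rho+m'}\prod_i\Nc(H_i'),\label{B1}\\
\|\mathrm{Amp}\|_X&\le C^mL^{C_0\rho}L^{-cm'}\prod_j(m_j!)^{-1}.\label{B2}
\end{align}
\end{lem}
\begin{proof}
For \eqref{B1}, freeze the two times and the momentum $q$ of each short rung, and bound its matrix by $V^{-1}\mu(q)$. The other momenta then form a decoration of the $H_i'$. Apply Lemma \ref{time} to the remaining time integrals; the cutoffs on long rungs have bounded norm in $X$. This gives $\Lc^{\rho+m'}\prod\Nc(H'_i)$. Undoing the freezing costs, for each short rung,
\[
\alpha^2T\int_{|\sigma|\lesssim1/\alpha}\big(p(\sigma)^{1/2}+\mf_*\big)\,d\sigma\lesssim1 .
\]
Here we used $1/\alpha\le L$ and $d\ge3$.

For \eqref{B2}, estimate all sums and integrals outside the ladders trivially, at a cost $L^{C_0\rho}$. At fixed times, a ladder is an entry of a product of matrices $U$ and bounded diagonal matrices. By Lemma \ref{rung} and \eqref{p1}, integrating $\|U\|$ in $\sigma$ gives $O(1)$. For a long rung it gives $O(\alpha^\delta)$.

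It remains to integrate in the later time $\bar t$ of each rung. The output of the later vertex must be a rail, so some adjacent rung has a larger $\bar t$. Hence $\bar t$ first decreases and then increases along the ladder. Such sequences of length $m_j$ fill a volume at most $(2T)^{m_j}/m_j!$. The powers of $T$ cancel the factor $\alpha^{2m_j}$.
\end{proof}

\subsection{Summation over the links}
\begin{lem}\label{links}
We have $P'\ge P/4$. For fixed delays,
\[
V^{-P'}\alpha^P\sum_{(r_p)}\int\prod_i\jb{Y_{H_i}}^{-2A}\prod_pdt_p\le C^P\varpi^{P'}.
\]
The sum is over momenta $r_p\in\Sc\setminus0$ which lie in prescribed balls and are conserved at each component. The bound persists if a supremum over the delays is taken inside the sum.
\end{lem}
\begin{proof}
Regard the components as the vertices of a graph whose edges are the links. Order the links by $|r_p|$, and build a spanning tree greedily from the largest ones. There are at most $2^P$ possible trees. The $P'$ momenta outside the tree determine the others.

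For a link outside the tree, bound $\alpha\int dt_p$ by $\alpha T$. Integrate the times of the tree links first, from the root outward, each against the factor $\jb{Y_H}^{-2A}$ of the component it leads to. We discard the factor of the root. By \eqref{YH} and \eqref{beta1}, a tree link contributes $O(\bar\beta(r_p))$.

Now contract all but the $n$ smallest links. Suppose $J_n>1$ classes of components remain, joined to one another by $P_n\le n$ links. The tree contains exactly $J_n-1$ of the $n$ smallest links.

Apply Lemma \ref{reduced}(2) to the classes that do not contain the closing edge. Let $j_2$ of them have two boundary links, both leaving. Let $j_1\le1$ have two boundary links, only one leaving. The remaining $j_3$ have at least three. Counting leaving ends, and then all ends, gives
\[
P_n\ge2j_2+j_1+j_3,\qquad2P_n\ge2j_2+2j_1+3j_3+1 .
\]
Adding these gives $3P_n\ge4(J_n-1)$.

So, among the $n$ smallest links, there are at most three times as many in the tree as outside it. For $n=P$ this gives $P'\ge P/4$. Since $\bar\beta\ge1$ is nonincreasing in $|r|$, it also gives
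\[
\prod_{p\text{ in the tree}}\bar\beta(r_p)\le\prod_{p\text{ outside}}\bar\beta(r_p)^3 .
\]
Now sum over the momenta outside the tree, using \eqref{varpi}.
\end{proof}

\subsection{Proof of Proposition \ref{graph}}
First consider the difference between the true melon and $\Mcal$, and for $\gamma<1$ the difference between the true triangle and $\Tc$. In these terms some gap lies in $\Sc$. We use Lemma \ref{time}, together with Proposition \ref{sharp} if $\gamma<1$ and Lemma \ref{onevertex}(3) if $\gamma=1$. The resulting bound is $\beta_*L^{-c}$.

Let $\Gamma$ be any other graph. Run the algorithm on each $H_i'$, and let $\mathsf s_2$ be the total number of 2-steps. By Lemma \ref{reduced}(1), every triple edge of $H_i'$ passes through the end of a link. A rung that is inner in $H_i'$ but not in $\Gamma$ lies next to the end of a link or a marked edge. So Proposition \ref{rigid} gives $\rho\le C_0(1+\mathsf s_2+P)$, and also $\mathsf s_2+P\ge1$. By \eqref{Nbound} and $P'\ge P/4$,
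\begin{equation}\label{gain}
\varpi^{P'}\prod_i\Nc(H_i')\le\Lc^{\rho+m'}L^{-c\rho}.
\end{equation}
By \eqref{tame}, this remains true with the loss needed for the weight $\jb y^{-A}$.

For $\gamma<1$ the left side of \eqref{gain} is also at most $\Lc^{\rho+m'}\beta_*L^{-c}$. If $P\ge1$ this holds because $\varpi\le\beta_*L^{-\kappa}$. If $\Gamma$ has no link and at least four vertices, it is Proposition \ref{sharp}. If $\Gamma$ has one vertex, one of its gaps is $0$ or $\pm r$. Both gaps then lie in $\Sc$, and $\Nc\lesssim\varpi$.

Take a weighted geometric mean of the two bounds. After decreasing $c$, we may insert a factor $\beta_*$ on the right of \eqref{gain} whenever the weight $\jb y^{\nu-A}$ is used. For $\gamma=1$ this is trivial.

Now multiply \eqref{B1} to the power $1-\vartheta$ by \eqref{B2} to the power $\vartheta$, where $\vartheta=\vartheta(d,\gamma)$ is small compared with $c/C_0$. Each long rung carries $\Lc L^{-c\vartheta}\le1$, and there are at most $2^m$ choices of long rungs. Section \ref{sec:packet} and Lemma \ref{links} then bound the contribution of $\Gamma$ by
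\[
C^mL^{-c\rho}\prod_j(m_j!)^{-\vartheta}.
\]
For the second and third estimates of the proposition there is an extra factor $\beta_*\|E\|_X$ or $\beta_*$. The sum over each $m_j$ converges to a constant. Since $\rho\le4N$, the factor $(C_0\rho)^{C_0\rho}C^\rho$ is at most $L^{c\rho/2}$. Summing over $\rho\ge1$ completes the proof. \qed

\section{The Ward identity and proof of Proposition \ref{cov}}\label{sec:ward}
For fixed $L$, all the norms in \eqref{boot} are finite, uniformly in $r$ and $t_0$. To see this, estimate each of the finitely many original graphs trivially as in Section \ref{sec:packet}. The norms are therefore continuous in $\zeta$.

We assume \eqref{boot} and $\|G-G^\kin\|_\infty\le1$ for some $\zeta\in[0,1]$. We shall improve all three bounds by a factor $2$, for suitable $K$ and $K'$. They hold at $\zeta=0$, where $G=G^\kin=G^0$ and $G'=G^0\Vc G^0=\partial G^0$. So they hold at $\zeta=1$. In Steps 1 and 2, constants not multiplied by a negative power of $L$ are independent of $K$ and $K'$.

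\emph{Step 1: Comparison with the kinetic kernel.} By \eqref{dyson},
\[
G-G^\kin=G^\kin\big(\Mcal[G]-\Mcal[G^\kin]\big)G+G^\kin\big(\Mcal[G^\kin]-\Sigma^\kin\big)G+G^\kin(\Tc+\Sigma_\rest)G .
\]
For $\gamma<1$, Lemmas \ref{melon} and \ref{disp} give
\begin{equation}\label{Tsmall}
\iint|\Tc|\lesssim\alpha^3T(1+TL^{-3/2})^2\le L^{-c}.
\end{equation}
So the last two terms are $O(L^{-c})$, by Lemma \ref{limit} and Proposition \ref{graph}. Let $w(t)$ be the supremum of $|G-G^\kin|$ over $[0,t]^2$. By causality and Lemma \ref{melon},
\[
w(t)\lesssim L^{-c}+T^{-1}\int_0^tw .
\]
Gronwall's inequality gives
\begin{equation}\label{close}
\|G-G^\kin\|_\infty\lesssim L^{-c}.
\end{equation}

\emph{Step 2: The norm in $X$.} Put $S=\Mcal+\Tc$, so that $\iint|S|\lesssim1$. Up to errors of size $L^{-c}$ in $X$, \eqref{dyson} gives $G=G^0+G^0SG$ and $G=G^0+GSG^0$. Substituting the second identity into the first,
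\[
G=G^0+G^0(S+SGS)G^0+O_X(L^{-c}).
\]
By \eqref{L1} we get $\|G\|_X\le C$, where $C$ is independent of $K$ and $K'$. We fix $K\ge2C$, large enough to bound $G^0$ and $G^\kin$ as well.

\emph{Step 3: The response.} The operation $\partial$ in \eqref{partial} obeys the Leibniz rule. A direct check on each entry gives $\partial G^0=G^0\Vc G^0$. Applying $\partial$ to $G=\sum G^0(\Sigma G^0)^n$, we obtain the Ward identity
\[
\partial G=G\Vc G+G(\partial\Sigma)G .
\]
Subtract this from \eqref{bs}. The difference $E=G'-\partial G$ satisfies
\begin{equation}\label{ward}
E=G\,\Sigma'[E]\,G+G\big(\Sigma'[\partial G]-\partial\Sigma\big)G .
\end{equation}

We claim that the last term is $O(\varepsilon_r)$ in $X$, if $c_1$ is small. For the remainder parts this is Proposition \ref{graph}, since $\|\partial G\|_X\lesssim K$. For the melon and the triangle we use \eqref{L1} and divide the vertex times into three regions.

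If all of them are at most $t_0$, both terms vanish.

If all of them exceed $t_0$, then $\partial$ acts as the difference in \eqref{shift}. Both terms are $O(\min(1,|r|)^\nu)$.

In the third region the times lie on both sides of $t_0$. By Lemma \ref{melon}, the melon contributes
\[
\alpha^2\int_0^T\sigma p(\sigma)\,d\sigma\lesssim\begin{cases}\alpha^2+L^{4\gamma-4},&\gamma<1,\\ T^{-\delta},&\gamma=1.\end{cases}
\]
For $\gamma<1$ the triangle contributes
\[
\alpha^3\int_0^Tp^{1/2}\int_0^T\sigma p^{1/2}\lesssim\alpha^3(1+TL^{-3/2})(T^{1/2}+T^2L^{-3/2})\lesssim\alpha^2+L^{\gamma-3/2}+L^{3\gamma-3}.
\]
All of these are at most $\beta_*L^{-c}$. This proves the claim and fixes $c_1$.

In the first term of \eqref{ward}, the parts $\Tc'[E]$ and $\Sigma'_\rest[E]$ contribute $O(L^{-c}\|E\|_X)$. We treat $\Mcal'[E]$ by Gronwall's inequality, as in Step 1. This gives
\[
\|E\|_\infty\lesssim\varepsilon_r+L^{-c}\|E\|_X .
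\]
On the other hand, \eqref{ward} and \eqref{L1} give $\|E\|_X\lesssim\|E\|_\infty+\varepsilon_r+L^{-c}\|E\|_X$. Hence $\|E\|_X\lesssim\varepsilon_r$.

At equal times, \eqref{shift} gives $|\partial G(t,t)|\lesssim\varepsilon_r$. So $|G'(t,t)|\lesssim\varepsilon_r$. Insert the packet expansion of $C'/e_0$ into \eqref{chi} to get
\[
\|\chi_r(t,t_0)\|\le C\varepsilon_r\jb{2(t-t_0)r}^{\nu-A}.
\]
For large $L$ this $C$ depends on $K$ but not on $K'$. We take $K'=2C$, which closes the bootstrap.

Proposition \ref{cov} is the entry $C_{12}(t,t)$ of \eqref{close} at $\zeta=1$, combined with \eqref{inv}. \qed

\section{Linearization and proof of Proposition \ref{stab}}\label{sec:lin}
Call a quantity \emph{moderate} if it is at most $e^{o(N)}$. Call it \emph{negligible} if it is at most $e^{-c'N}$ for some $c'>0$ independent of $L$.

\emph{Step 1: Bounds for the series.} Let $\mathrm db_m$ be the differential of $b_m$ with respect to the data. Perturb the data by $\eta\jb k^{-2d}g'_k$, where the $g'_k$ are new independent Gaussians. The spectrum becomes $\varphi_\ini+\eta^2\jb k^{-4d}$. By Proposition \ref{cov} with $s=4d$, we have $\Eb\|b_m\|_{L^2}^2\lesssim L^d$ for $|\eta|\le\eta_0$, with $\eta_0$ independent of $L$.

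Now $b_m$ is a polynomial in $\eta$ of degree at most $2N+1$. Bernstein's inequality bounds the derivative at $0$ of a polynomial of degree $D$ by $D/\eta_0$ times its supremum on $[-\eta_0,\eta_0]$. Averaging over $g'$ gives a Hilbert--Schmidt norm, so
\[
\Eb\|\mathrm db_m(t)\|_{H^{2d}\to L^2}^2\lesssim N^2L^d .
\]
The case $s=42d$ gives $\Eb\|b_m(t)\|^2_{H^{20d}}\lesssim L^d$. Let $K_0=e^{N/(\log N)^2}$. By Markov's inequality, outside an event of probability $K_0^{-1}$, both norms are at most $K_0$ in $L^2([0,T])$ for all $m\le N$. We work outside this event.

The derivative $\partial_tb_m$ is a combination of terms $\mathcal C(b_{m_1},b_{m_2},b_{m_3})$ with $m_1+m_2+m_3<m$. Estimate the factor of lowest index in $L^\infty_t$ and the other two in $L^2_t$. For $B_m=\max_{m'\le m}\sup_t\|b_{m'}\|_{H^{20d}}$ this gives $B_m\le CN^3K_0^2B_{\lfloor m/3\rfloor}$ when $m\geq1$. After $O(\log N)$ iterations we see that $B_N$ is moderate. The equation for $\mathrm db_m$ then shows that $\sup_t\|\mathrm db_m\|_{H^{2d}\to L^2}$ is moderate too.

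\emph{Step 2: The approximate solution.} Since $z(\lambda_0)=1$, the function $a^{[N]}$ solves \eqref{aeq} with $z=1$, up to terms of degree greater than $N$ in $\lambda_0$. This error is negligible in $H^{20d}$, and its differential is negligible from $H^{2d}$ to $L^2$.

Undo the transformations of Section \ref{sec:prep}, using the phase $2\alpha V^{-1}\int_0^t\|a^{[N]}\|_2^2$. We obtain a function $U$ with $U(0)=u(0)$ and $|\widehat U|=|a^{[N]}|$. Both $U$ and $\mathrm dU$ are moderate, and $U$ solves \eqref{nls} up to an error with the same negligible bounds.

Let $S(t,t')$ be the propagator of
\begin{equation}\label{lin}
\partial_tw=-i\Delta w+i\alpha(2|U|^2w+U^2\bar w).
\end{equation}
It preserves $\operatorname{Im}\langle w_1,w_2\rangle$. Therefore $S(0,t)=-iS(t,0)^*i$, where the adjoint is taken over $\Rb$. Fix $T'\le T$ and let $M=\sup_{t\le T'}\|S(t,0)\|_{L^2\to L^2}$. Then $\|S(t,t')\|\le M^2$ for $t,t'\le T'$.

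The operator $\mathrm dU$ solves \eqref{lin} up to a negligible error. So for a moderate $K$, a negligible $\varepsilon$ and any $B\ge1$,
\begin{equation}\label{low}
\|S(t,0)P_{\le B}\|\le CB^{2d}(K+\varepsilon M^2),
\end{equation}
where $P_{\le B}$ projects onto $|k|\le B$.

\emph{Step 3: High frequencies.} Let $\mu(k)=\min(1,\jb k/B)$. After enlarging $K$, we claim that solutions of \eqref{lin} satisfy, for $1\le j\le8d$ and any $t_1\le T'$,
\begin{equation}\label{energy}
\sup_{t\le T'}\|\mu^j\widehat w\|_2^2\le\|w(t_1)\|_2^2+\frac KB\sup_{t\le T'}\|\mu^{j-1}\widehat w\|_2^2 .
\end{equation}
Differentiate $\|\mu^j\widehat w\|_2^2$ in time. The potential $|U|^2$ is real, so it enters only through
\[
|\mu(k)^{2j}-\mu(k')^{2j}|\lesssim B^{-1}\jb{k-k'}^{2j}\mu(k)^{j-1}\mu(k')^{j-1}.
\]
In terms of the profile $e(-t|k|^2)\widehat w(k)$, the term with $U^2\bar w$ carries the phase $e(-t\omega)$, where $\omega=|k|^2+|k'|^2$. Write $e(-t\omega)=(1-2\pi i\omega)^{-1}(1+\partial_t)e(-t\omega)$ and integrate by parts. Then use
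\[
\mu(k)^{2j}/\jb\omega\lesssim B^{-2}\jb{k+k'}^j\mu(k)^{j-1}\mu(k')^{j-1}.
\]
The time derivative of $U^2$ is moderate in $H^{20d-2}$. The time derivative of the profile is bounded by $K$ times the profile in the weighted norm. This proves \eqref{energy}.

Iterating \eqref{energy} for $B\ge2K$, and taking adjoints, we get
\begin{equation}\label{high}
\|S(t,0)P_{>B}\|=\|P_{>B}S(0,t)\|\le2+(K/B)^{4d}M^2 .
\end{equation}

\emph{Step 4: Conclusion.} Choose $B=K^4$, with $K$ large. By \eqref{low} and \eqref{high},
\[
M\le CK^{8d+1}+2K^{-12d}M^2 .
\]
The quantity $M$ is continuous in $T'$ and equals $1$ at $T'=0$. Hence $M\le2CK^{8d+1}$ up to $T'=T$.

Thus $S(t,t')$ is moderate on $L^2$. Differentiating \eqref{lin} in space $d$ times and using Duhamel's formula, we see that it is moderate on the algebra $H^d$. As long as $u$ exists, $w=u-U$ therefore satisfies
\[
\|w\|_{L^\infty_tH^d}\le(\text{moderate})\cdot\big(\text{negligible}+\|w\|_{L^\infty_tH^d}^2+\|w\|_{L^\infty_tH^d}^3\big).
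\]
By continuity, $w$ stays negligible and $u$ exists on $[0,T]$. The data are almost surely smooth, so $u$ is smooth by persistence of regularity. \qed

\appendix
\section{Miscellaneous results}
\subsection{Proof of Lemma \ref{disp}}\label{app:disp}
Let $M$ be dyadic with $L\le M<2L$, and define
\[
P_M(\theta)=M^{-1}\#\{|m|\le M:\operatorname{dist}(\theta m,\Zb)\le1/M\}.
\]
Taking differences of points gives $p(\sigma)\lesssim\prod_{j\le d}P_M(2\sigma/L_j^2)$. For $|\sigma|\lesssim L$ each factor is $O(\jb\sigma^{-1})$. It remains to consider $\sigma\ge L$.

Let $\gamma<1$. A planar lattice of covolume $1$, whose shortest vector has length $l$, has $O(1+1/l)$ points in $[-1,1]^2$. Apply this to the points $(m/M,M(\theta m-n))$, with $\theta=2\sigma/L_j^2$. Suppose $P_M(\theta)\ge\mu\ge C/L$. Then there are integers $1\le q\lesssim1/\mu$ and $n$ with $|q\theta-n|\lesssim1/(\mu L^2)$.

Since $1/L\lesssim\theta\lesssim T/L^2$, we must have $1\le n\lesssim qT/L^2$. This forces $\mu\lesssim T/L^2$. Summing over $q$ and $n$, we find that these $\sigma$ have measure $O(T/(\mu L)^2)$. For $\mu\le C/L$ this bound is trivial.

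Now sum over dyadic $\mu$ with $1/L\lesssim\mu\lesssim T/L^2$, and apply H\"older's inequality to three of the factors. This gives \eqref{p2}. It also gives $\int_L^{2T}p^{1-\delta}\lesssim(T/L^2)^{2-3\delta}$, which implies \eqref{p1} for small $\delta$.

Let $\gamma=1$ and $\delta=1/10$. Let $t_j=\ell_j^{-2}$ range over a compact subinterval of $(0,\infty)$, and let $\theta\ge1/M$. For $m\ne0$, the set of $t_j$ with $\operatorname{dist}(t_j\theta m,\Zb)\le1/M$ has measure $O(M^{-1}+|m|^{-1})$. So $P_M(t_j\theta)$ has average $O(M^{-1}\log M)$. By Jensen's inequality and the Borel--Cantelli lemma, almost every $(\ell_j)$ satisfies
\[
\int_{1/M}^{M^\delta}\prod_{j\le3}P_M(\ell_j^{-2}\theta)^{1-\delta}\,d\theta\le M^{-3+5\delta}\qquad\text{for all large dyadic }M .
\]
This is our genericity condition. It bounds the part $\sigma\ge L$ of \eqref{p1} by $O(L^{7\delta-1})$. \qed

\subsection{Proof of Lemma \ref{kin}}\label{app:kin}
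By the remark after Lemma \ref{melon}, \eqref{two} is an ordinary differential equation in $Z_s$ with a polynomial right side. By compactness and analytic dependence on parameters, it suffices to solve it on $[0,\tau_*]$ for $f=\varphi_\ini$ and $z_1,z_2\in[0,1]$.

The diagonal entries are $\varphi_{jj}(\tau)=\varphi(z_j^2\tau)$. Put $R_j(\tau,\tau')=\exp(z_j^2\int_{\tau'}^\tau\Dc^+[\varphi_{jj}])$. All entries must solve
\[
\varphi_{ij}(\tau)=R_i\overline{R_j}(\tau,0)\varphi_\ini+z_iz_j\int_0^\tau R_i\overline{R_j}(\tau,\tau')\,\Gc[\varphi_{ij}(\tau')]\,d\tau' .
\]
The operator $\Gc$ has a positive kernel and is bounded on $Z_s$. So it is bounded on $\jb k^{-s}L^\infty$ for each $s>d$. For $i=j$, local iteration and uniqueness show that $\varphi_{jj}\ge0$. The Picard iterates starting from $0$ are then nonnegative and at most $\varphi_{jj}$.

By induction and Cauchy--Schwarz, the iterates for $i\ne j$ are bounded in modulus by $\sqrt{\varphi_{11}\varphi_{22}}$. They therefore converge on all of $[0,\tau_*]$ to a rapidly decaying solution. Finally, $\Gc$ commutes with translations, and the $R_j$ have bounded derivatives in $k$. So each $k$ derivative of $\varphi_{ij}$ solves a linear Volterra equation whose source involves only lower derivatives. By Gronwall's inequality $\varphi_{ij}$ is Schwartz, and hence lies in $Z_s$. \qed

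\subsection{Time integrals}
\begin{lem}\label{time}
Let $1\le n\le2N$. Let $\mathfrak P$ be a product of $O(n)$ atoms whose arguments are among $t,t',t_1,\dots,t_n$ and constants. Put
\[
I(\mathbf\Omega)=\int_{[0,T]^n}\mathfrak P\;e\Big(\sum_v\Omega_vt_v\Big)\,dt_1\cdots dt_n .
\]
Suppose $\mathbf\Omega$ runs through a family of at most $L^{C_0n}$ vectors, with at most $M$ in any cube of side $1/T$. Then $\sum\|I(\mathbf\Omega)\|_X\le\Lc^nT^nM$.
\end{lem}
\begin{proof}
Fix the relative order of all the variables and of the $O(n)$ constants and endpoints in the atoms. There are at most $(C_0n)!\le\Lc^n$ choices. Then $I$ is an atom times a product of integrals
\[
\int_{b<t_1<\dots<t_m<b'}e\Big(\sum_j\xi_jt_j\Big)\,dt_1\cdots dt_m .
\]
Here $b,b'$ are consecutive points that are not integrated, and each $\xi_j$ is some $\Omega_v$ plus a constant. Let $\Xi_j=\xi_j+\dots+\xi_m$ and $\Xi_{m+1}=0$. The integral is a convolution of exponentials, and equals
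\[
e(b\,\Xi_1)\,e^{(b'-b)/T}\int_\Rb e\big(\omega(b'-b)\big)\prod_{j=1}^{m+1}\frac1{T^{-1}+2\pi i(\omega-\Xi_j)}\,d\omega .
\]
Its norm in $X$ is at most $(CT)^m\int\prod_j\jb{\omega-T\Xi_j}^{-1}d\omega$.

Sum this over the unit intervals that contain the $T\Xi_j$. There are at most $L^{C_0n}$ of them for each $j$. Each of the sums with $2\le j\le m$ is $O(n\log L)$, uniformly in $\omega$. The remaining integral and the sum with $j=1$ give $O((n\log L)^2)$. Each choice of intervals accounts for at most $C_0^nM$ vectors.
\end{proof}

\end{document}
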